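\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hyp}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
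\allowdisplaybreaks

\begin{document}
\title[The Faber--Krahn inequality for the Lam\'e and Stokes systems]{The Faber--Krahn inequality for the Lam\'e and Stokes systems on planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For open planar sets of finite area, we study the first Dirichlet eigenvalue of the Lam\'e system and of its incompressible limit, the Stokes system. We show that the disk is the unique minimizer at given area whenever the Poisson ratio is sufficiently close to $1/2$. This proves a conjecture of Henrot, Lemenant and Privat, and it answers the question of Henrot, Mazari-Fouquer and Privat for the planar Stokes operator. Nothing is assumed about the regularity or the topology of the sets, and the deficit controls the square of the Fraenkel asymmetry. The proof treats stream function and velocity as independent components in a product space and compares the resulting form with a scalar Dirichlet form. The coupling is restored by two estimates for the Helmholtz decomposition whose constants do not depend on the domain.
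\end{abstract}

\maketitle

\section{Introduction}
The first Dirichlet eigenvalue of the Lam\'e system determines the fundamental frequency of an elastic body that is fixed along its boundary. That of the Stokes system is the slowest rate at which a viscous fluid in a container comes to rest. In both cases one may ask which shape of given area makes the eigenvalue smallest. For a membrane the answer is the disk, by the theorem of Faber and Krahn. The symmetrization behind this theorem, however, sees only the modulus of a vector field and loses all control of its divergence.

Let $\Omega\subset\R^2$ be a non-empty open set of finite area. After division by the shear modulus, the Lam\'e eigenvalue problem reads
\begin{alignat}{2}
-\Delta v-\tau\nabla\Div v&=\Lambda v&\quad&\text{in }\Omega,\label{lame1}\\
v&=0&&\text{on }\partial\Omega.\label{lame2}
\end{alignat}
Here $\tau=(\lambda+\mu)/\mu=1/(1-2\nu)$, where $\lambda,\mu$ are the Lam\'e constants and $\nu$ is the Poisson ratio. The first eigenvalue is
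\[
\Lambda_\tau(\Omega)=\inf_{0\ne v\in H^1_0(\Omega,\R^2)}\frac{\int_\Omega|\nabla v|^2+\tau(\Div v)^2}{\int_\Omega|v|^2}.
\]
For $\tau=\infty$ the infimum is taken over divergence-free fields, which gives the first Stokes eigenvalue. On the unit disk $\DD$, the rotational field $J_1(j_{1,1}r)e_\theta$ is an eigenfunction with eigenvalue $j_{1,1}^2$ for every $\tau$. As usual, $j_{m,n}$ is the $n$-th positive zero of the Bessel function $J_m$.

For the Stokes operator, Henrot, Mazari-Fouquer and Privat \cite{HMP24} proved that an optimal quasi-open set exists and that the disk satisfies the optimality conditions of first and second order. They also showed that the ball is not optimal in $\R^3$, and they left global optimality of the disk open. For the Lam\'e system, Henrot, Lemenant and Privat \cite{HLP24} proved that the disk is a local minimizer with respect to smooth deformations if $\nu>0.35$, but not a global one if $\nu\le0.4$. They conjectured that it is a global minimizer for all $\nu$ above some threshold smaller than $1/2$.

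On simply connected domains, the stream function turns the Stokes problem into the buckling problem for a clamped plate. Here optimality of the disk is the conjecture of P\'olya and Szeg\H{o} \cite{PS51}; see \cite{Sze50,AB03} for classical partial results. It has recently been proved by a calibration that compares the buckling load with the first eigenvalue of the Dirichlet Laplacian. We refer to Dai, Sun and Zhang \cite{DSZ26}, who extend the planar comparison up to dimension $47$, and to the references given there. If $\Omega$ has holes, the buckling inequality bounds $\Lambda_\infty(\Omega)$ only in terms of the area of $\Omega$ together with its holes. For finite $\tau$ it gives no lower bound on any domain, since $\Lambda_\tau\le\Lambda_\infty$.

We prove that there are absolute constants $\tau_0<\infty$ and $c>0$ such that
\begin{equation}\label{main}
|\Omega|\,\Lambda_\tau(\Omega)\ge\pi j_{1,1}^2+c\,\Aa(\Omega)^2\qquad(\tau_0\le\tau\le\infty)
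\end{equation}
for every $\Omega$. Here $\Aa(\Omega)$ is the Fraenkel asymmetry, the infimum of $|\Omega\triangle B|/|\Omega|$ over all disks $B$ with $|B|=|\Omega|$. This settles both problems. We do not determine the value of the threshold.

Our setting resembles the scheme used by Plo\ss{} \cite{Plo24} for fourth-order operators with Wentzell boundary conditions. There, two quantities that are tied to each other, a function and its trace, become independent components in a product space, and a \emph{primary} form on that space is studied through a scalar \emph{subsidiary} form of lower order. We borrow this terminology, though none of the theorems of \cite{Plo24}. Our components are a stream function $u$ and the rotated field $y=v^\perp$, which for an incompressible flow are tied by $y=\nabla u$. Our subsidiary form is the Dirichlet integral of functions that take free constant values on the holes. The two forms are linked by a nonlinear map $(u,y)\mapsto V$. For $y=\nabla u$ this link is a calibration of the kind used for the buckling problem, and we claim no priority for that case. We show that it survives the decoupling, with an error that is quadratic in $\nabla u-y$.

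The main difficulty is to absorb this error, which is the gradient part in the Helmholtz decomposition of $v$. Its usual bound by $\Div v$ involves the first non-trivial Neumann eigenvalue of $\Omega$, which can be arbitrarily small for sets arbitrarily close to the disk. We replace the missing Poincar\'e inequality by a relative isoperimetric inequality with weight $|v|$. It holds up to a term that is negligible compared with the excess in the calibration.

In Section~\ref{setting}, we introduce the two forms and compare them (Theorem~\ref{comparison}). Section~\ref{application} contains the estimates for the gradient part (Lemma~\ref{interpolation} and Proposition~\ref{gradientpart}) and the proof of \eqref{main} (Theorem~\ref{FK}). In Section~\ref{further}, we deduce that there is exactly one critical Poisson ratio, and we obtain the optimal decay rate for planar viscous flows in terms of the area.

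\section{The setting of nested forms}\label{setting}
In this section we bound a form for pairs $(u,y)$ from below by a scalar one. All functions are real-valued, $\|\cdot\|_T$ is the norm of $L^2(T)$, and $C,c$ denote positive absolute constants that may change from line to line. We abbreviate $\alpha=j_{0,1}$ and $\beta=j_{1,1}$. The only numerical information we use is (cf.\ \cite{Wat44})
\begin{equation}\label{numbers}
\alpha^2<5.79,\qquad\beta^2>14.68,\qquad J_1(\alpha)>0.519,\qquad-0.403<J_0(\beta)<0.
\end{equation}
Until the proof of Theorem~\ref{FK} we assume the following.

\begin{hyp}\label{hypOmega}
The set $\Omega\subset\R^2$ is open and bounded, has smooth boundary, and satisfies $|\Omega|=\pi$. It need not be connected.
\end{hyp}

\subsection{The subsidiary form}
\begin{definition}
Let $D(\fb)$ be the space of compactly supported Lipschitz functions on $\R^2$ whose gradient vanishes almost everywhere outside $\Omega$, and put $\fb(V)=\|\nabla V\|_\Omega^2$. For $0\le V\in D(\fb)$ and $t>0$ we write
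\[
E_t=\{V>t\}\subset\R^2,\qquad m(t)=|E_t\cap\Omega|,\qquad\delta(t)=\Per(E_t)-\sqrt{4\pi m(t)}.
\]
\end{definition}

The set $E_t$ may contain holes of $\Omega$, but they are not counted in $m(t)$. By the isoperimetric inequality, $\delta\ge0$. Symmetrization of functions that are constant on holes goes back to \cite{PW50}, and the test function in the proof of (ii) below is in the spirit of \cite{Bos86}.

\begin{lemma}\label{scalar}
Let $0\le V\in D(\fb)$ with $\|V\|_\Omega=1$.
\begin{enumerate}[\upshape(i)]
\item We have $\fb(V)\ge\alpha^2$.
\item There are absolute constants $\eps_0,t_0,c_0\in(0,1)$ and $t_1>1$ such that $\fb(V)-\alpha^2\le\eps\le\eps_0$ implies $m(t_0)\ge3\pi/4$ and
\begin{gather}
\int_0^{t_0}\delta(t)\dx t+\int_{\Omega\cap\{V\le t_0\}}(c_0-|\nabla V|)_+^2\le C\eps,\label{deficit}\\
\|(V-t_1)_+\|_\Omega\le C\eps,\label{top}\\
|T|^2\le C\Big(\int_TV+\eps^{1/2}\Big)\quad\text{for all measurable }T\subset\Omega.\label{nondeg}
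\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $V^*$ be the radially decreasing rearrangement of $V|_\Omega$ on $\DD$, and put $r_t=\sqrt{m(t)/\pi}$. As $\nabla V$ vanishes outside $\Omega$, we have $m(t)>0$ for $t<\max V$. For the same reason, the coarea formula and the Cauchy--Schwarz inequality give, for almost all such $t$,
\[
2\pi r_t\le\Per(E_t)\le\|\nabla V\|_\infty|m'(t)|,\qquad\Per(E_t)^2\le|m'(t)|\,\Big|\frac{\mathrm d}{\mathrm dt}\int_{E_t}|\nabla V|^2\Big|.
\]
The first estimate shows that $V^*$ is Lipschitz and vanishes on $\partial\DD$. The second gives
\[
\alpha^2\le\|\nabla V^*\|_\DD^2=\int_0^{\max V}\frac{4\pi m(t)}{|m'(t)|}\dx t\le\fb(V).
\]

(ii) Let $\varphi_1>0$ be the normalized first Dirichlet eigenfunction of $\DD$. Since $V^*\ge0$, the spectral gap yields $\|V^*-\varphi_1\|_{H^1(\DD)}^2\le C\eps$. For $t_1=1+\max\varphi_1$ we have $(V^*-t_1)_+\le(V^*-\varphi_1)^2$, so \eqref{top} follows from the embedding $H^1(\DD)\subset L^4(\DD)$.

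Next, $\int_TV$ is at least the integral of $V^*$ over the outer annulus of area $|T|$, and $\varphi_1(r)\ge c(1-r)$. This proves \eqref{nondeg}. The choice $T=\Omega\cap\{V\le t_0\}$ shows that $m(t_0)\ge3\pi/4$ if $t_0$ and $\eps_0$ are small.

By Ryff's theorem \cite[Chapter~2, Section~7]{BS88}, we can write $V=V^*\circ\varrho$ almost everywhere in $\Omega$, where $\varrho\colon\Omega\to[0,1]$ has the same distribution as the radius on $\DD$. Put $g=|\varphi_1'|$. Then $\|g\circ\varrho\|_\Omega^2=\alpha^2$ and, by the coarea formula,
\[
\int_\Omega g(\varrho)|\nabla V|=\int_0^\infty g(r_t)\Per(E_t)\dx t=\int_0^\infty g(r_t)\delta(t)\dx t+\int_\DD\nabla V^*\cdot\nabla\varphi_1.
\]
The last integral equals $\alpha^2\int_\DD V^*\varphi_1$. Hence
\[
\big\||\nabla V|-g(\varrho)\big\|_\Omega^2+2\int_0^\infty g(r_t)\delta(t)\dx t=\fb(V)-\alpha^2+\alpha^2\|V^*-\varphi_1\|_\DD^2\le C\eps.
\]
This implies \eqref{deficit}, because $r_{t_0}\ge\sqrt3/2$ and $g$ is positive on $[\sqrt3/2,1]$.
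\end{proof}

\subsection{Radial profiles}
The link between the two forms is built from the extremals on the disk. For $0\le r\le1$ let
\[
U=\frac1{\beta^2}\Big(1-\frac{J_0(\beta r)}{J_0(\beta)}\Big),\qquad W=-U',\qquad\Phi=\frac{J_0(\alpha r)}{\alpha J_1(\alpha)}.
\]
These functions are positive on $(0,1)$ and vanish at $r=1$. Moreover, $W'(1)=\Phi'(1)=-1$ and
\begin{equation}\label{bessel}
W''+\frac{W'}r+\Big(\beta^2-\frac1{r^2}\Big)W=0,\qquad\Phi''+\frac{\Phi'}r+\alpha^2\Phi=0.
\end{equation}
We also need
\begin{gather*}
D=W^2+UW',\qquad Y=(\Phi'^2-\Phi\Phi'')-(W'^2-WW''),\\
G=\frac{2W^2}{r^2}+\frac{\Phi\Phi'-WW'}r.
\end{gather*}
Eliminating the second derivatives by \eqref{bessel}, and then differentiating, we find
\begin{gather}
Y=\Phi'^2+\alpha^2\Phi^2-W'^2-\Big(\beta^2-\frac1{r^2}\Big)W^2+\frac{\Phi\Phi'-WW'}r,\label{Yalg}\\
(rY)'=-G.\label{Yode}
\end{gather}

It is convenient to use the variable $s=1-r^2$. A dot denotes $\mathrm d/\mathrm ds$, while a prime still denotes $\mathrm d/\mathrm dr$. We define entire functions $P,R,Q$ of $s$ by
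\[
U=\tfrac18s^2P,\qquad W=\tfrac12rsR,\qquad\Phi=\tfrac12sQ.
\]
Then $R=P+s\dot P/2$. The product formulae for $J_1$ and $J_0$ give
\begin{equation}\label{products}
R=\prod_{n\ge2}\Big(1+\frac{\beta^2s}{j_{1,n}^2-\beta^2}\Big),\qquad Q=\prod_{n\ge2}\Big(1+\frac{\alpha^2s}{j_{0,n}^2-\alpha^2}\Big),
\end{equation}
so $P,R,Q$ have positive Taylor coefficients. From \eqref{bessel} we obtain
\begin{equation}\label{taylor}
\begin{gathered}
R=1+s+\Big(1-\frac{\beta^2}{24}\Big)s^2+\Big(1-\frac{\beta^2}{16}\Big)s^3+\dots,\\
P=1+\frac23s+\frac12\Big(1-\frac{\beta^2}{24}\Big)s^2+\dots,\qquad Q=1+\frac s2+\frac{8-\alpha^2}{24}s^2+\dots.
\end{gathered}
\end{equation}

\begin{lemma}\label{profiles}
For $0<s\le1$ the following holds.
\begin{enumerate}[\upshape(i)]
\item $\frac34\le P/R\le1$ and $8D/s^2\ge P^2e^{-s/2}\ge1+\frac7{10}s$.
\item The function $\ell=(\Phi W+U\Phi')/D$ satisfies $\ell^2\le1-\frac25s^2$.
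\item We have $Y=s^3\widehat Y$ and $G=s^2\widehat G$ with entire functions $\widehat Y,\widehat G$ of $s$, and $\widehat G(0)=\frac12$. The function
\[
k=\frac1D\Big(\frac{rU}{2W}(G-Y)-r^2Y\Big)
\]
satisfies $|k|\le s/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=\dot P/P$, $K=\dot R/R$ and $M=\dot Q/Q$, regarded as functions of $s$.

(i) By \eqref{products} and Rayleigh's sum $\sum_{n\ge1}j_{1,n}^{-4}=1/192$, we have on $[0,1]$
\[
-\dot K\ge-\dot K(1)=\frac{\beta^4}{192}-1>\frac19.
\]
From $R=P(1+sL/2)$ we get $s\dot L+L=(2+sL)(K-L)$. Furthermore, $L>0$, $L(0)=\frac23$ and $\dot L(0)=\frac59-\frac{\beta^2}{24}<0$. At a first zero of $\dot L$ in $(0,1]$ we would have $\ddot L\ge0$, whereas differentiating the equation gives
\[
s\ddot L=\frac{L^2}{2+sL}+(2+sL)\dot K<\frac29-\frac29=0.
\]
Hence $\dot L<0$ on $[0,1]$. Since $L(1)=\beta^2/(4-4J_0(\beta))-2>\frac35$, we conclude that $\frac35\le L\le\frac23$. This yields the bounds for $P/R$, as well as $P\ge e^{3s/5}$. Finally, $D=U^2(W/U)'$ and $W/U=2r(2/s+L)$, whence
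\[
\frac{8D}{s^2P^2}=1-\frac s2+\frac{s^2L}4-\frac{r^2s^2\dot L}2\ge1-\frac s2+\frac{s^2}8\ge e^{-s/2}.
\]

(ii) By \eqref{products} and \eqref{taylor}, $M\le\frac12$ and $\dot M\ge\dot M(0)=(5-\alpha^2)/12>-\frac1{15}$. Thus $g=Q/P$ is decreasing, $0<g\le1$, and
\[
\ddot g=g\big((L-M)^2-\dot L+\dot M\big)\ge-\tfrac1{15}.
\]
It follows that $0\le g-s\dot g\le1+s^2/30$. Now $\Phi W+U\Phi'=\frac18rs^2P^2(g-s\dot g)$, so (i) gives
\[
\ell^2\le(1-s)e^s\Big(1+\frac{s^2}{30}\Big)^2\le\Big(1-\frac{s^2}2\Big)\Big(1+\frac{s^2}{30}\Big)^2\le1-\frac25s^2.
\]

(iii) Both $Y$ and $G$ are even entire functions of $r$, hence entire in $s$. Let $Y_n$, $G_n$, $S_n$ be the Taylor coefficients at $s=0$ of $Y$, $G$ and $S=s^2R^2$. We have
\[
G=\frac S2+\frac14\frac{\mathrm d}{\mathrm ds}\big((1-s)S-s^2Q^2\big).
\]
By \eqref{taylor}, $G_0=G_1=0$, $G_2=\frac12$ and $G_3=(13+\alpha^2-\beta^2)/12<\frac7{20}$. In general,
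\[
4G_n\le(n+1)S_{n+1}-(n-1)S_n.
\]
For $n=4$ the right-hand side equals $11-19\beta^2/24<0$. By \eqref{products} and $\dot R(0)=1$, each Taylor coefficient of $\dot R$ is at most the corresponding one of $R$. Therefore $(n-1)S_{n+1}\le2S_n$, and the right-hand side is negative for $n\ge5$ as well. In particular, $\widehat G\le\frac12+\frac7{20}s$.

Equation \eqref{Yode} reads $G=2(1-s)\dot Y-Y$, that is,
\[
(2n+2)Y_{n+1}=(2n+1)Y_n+G_n.
\]
As $Y_0=0$, we get $Y_1=Y_2=0$ and $Y_3=\frac1{12}$. If $Y_n<0$ for some $n\ge4$, then $Y_{j+1}\le\frac{2j+1}{2j+2}Y_j<0$ for all $j\ge n$, which is impossible for an entire function. So all $Y_n$ are non-negative. Consequently $s\dot Y\ge3Y$, and $\widehat Y$ is convex on $[0,1]$. Since
\[
\widehat Y(1)=\frac1{2J_1(\alpha)^2}-\frac1{4J_0(\beta)^2}<\frac13,
\]
we have $0\le\widehat Y\le(1+3s)/12$.

Now $k=-s^3\Theta/(8D)$, where
\[
\Theta=8r^2\widehat Y+\frac PR\big(s\widehat Y-\widehat G\big).
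\]
The bound for $\widehat G$ gives $\Theta\ge-\frac12(1+\frac7{10}s)$. On the other hand, $Y-G=2Y-2r^2\dot Y\le s^2\widehat Y(2s-6r^2)$. Together with (i), this shows
\[
\Theta\le\widehat Y\Big(\frac72r^2+2s\Big)\le\frac{(1+3s)(7-3s)}{24}\le\frac12\Big(1+\frac7{10}s\Big).
\]
The lower bound for $D$ in (i) finishes the proof.
\end{proof}

\subsection{The primary form on the product space}
By Lemma~\ref{profiles}~(i), the map
\[
(\theta,r)\mapsto(u,w)=\theta\big(\tfrac18sP,\tfrac12rR\big)
\]
has positive Jacobian $\theta D/s^2$, also at $s=0$. It is therefore a diffeomorphism from $(0,\infty)\times[0,1]$ onto the punctured closed quadrant $[0,\infty)^2\setminus\{0\}$. For $u>0$ we put $\kappa=\theta/s$, so that $(u,w)=\kappa(U(r),W(r))$. In this way $r,s,k,\ell$ become functions of $(u,w)$.

\begin{definition}
Let $F=\Phi\Phi'-WW'-rY$. For $(u,w)=\kappa(U(r),W(r))$ we set
\begin{gather*}
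\Psi=\kappa\Phi,\qquad p=-\frac{r^2Y}{W^2},\qquad f=\kappa^2F,\\
a=-\kappa W',\qquad b=-\frac{\kappa W}r,\qquad q=-\kappa\Phi'.
\end{gather*}
\end{definition}

Thus $\Psi$ maps stream function and speed of the rotational field to the first Dirichlet eigenfunction of the disk, and $a,b$ are the eigenvalues of the Hessian of that stream function. Subscripts $u$ and $w$ denote partial derivatives.

\begin{lemma}\label{identities}~
\begin{enumerate}[\upshape(i)]
\item The functions $\Psi$, $p$ and $f/w$ extend smoothly to the punctured closed quadrant and are homogeneous of degree $1$, $0$ and $1$. For $u=0$ we have $\Psi=w$ and $p=f/w=0$. Moreover, $|\Psi_u|\le Cs$, $|wp_u|\le C$, and there is $K_0\ge1$ with
\begin{equation}\label{equiv}
K_0^{-1}\max\{u,w\}\le\Psi(u,w)\le K_0\max\{u,w\}.
\end{equation}
\item For $u,w>0$ we have $\Psi_w=\ell$, $2p+wp_w=2k$, $w\Psi_u+a\Psi_w=q$, and
\begin{gather}
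f_u+wp_ub=-2q\Psi_u,\qquad f_w+2kb=2a-2q\Psi_w,\label{id1}\\
f/w+w^2p_u+2ka=2b,\label{id2}\\
fb/w=q^2+\alpha^2\Psi^2-a^2+b^2-\beta^2w^2.\label{id3}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the definition of $G$, we have $F=r(G-Y)-2W^2/r$. Hence
\[
\Psi=\frac{\theta Q}2,\qquad p=-\frac{4s\widehat Y}{R^2},\qquad\frac fw=\theta\,\frac{2\widehat G-2s\widehat Y-R^2}R,
\]
which gives everything except the bound for $\Psi_u$. The chain rule yields
\begin{equation}\label{chain}
\partial_u=\frac1D\Big(W'\partial_\kappa-\frac W\kappa\partial_r\Big),\qquad\partial_w=\frac1D\Big(W\partial_\kappa+\frac U\kappa\partial_r\Big),
\end{equation}
where $\partial_r$ is taken at fixed $\kappa$. So $\Psi_u=(\Phi W'-W\Phi')/D$. This is $O(s)$, because $\Phi-W=O(s^3)$ by \eqref{taylor}.

(ii) Put $h=w^2p=-\kappa^2r^2Y$. By \eqref{Yode}, $\partial_rh=\kappa^2r(G-Y)$. Now \eqref{chain} gives $\Psi_w=\ell$ and $h_w=2kw$, as well as $w\partial_u+a\partial_w=-\partial_r$. This proves the first three claims. Since $b=-w/r$, the identities \eqref{id1} are the components of
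\[
\mathrm df-r^{-1}\mathrm dh=2a\,\mathrm dw-2q\,\mathrm d\Psi.
\]
Evaluated on $\partial_\kappa$, this equation is the definition of $F$. Evaluated on $\partial_r$, it reads $F'+(r^2Y)'/r=2\Phi'^2-2W'^2$. The left-hand side equals $(\Phi\Phi'-WW')'+Y$, so this is the definition of $Y$. Next,
\[
f+wh_u+ah_w=f-\partial_rh=-2\kappa^2W^2/r=2wb,
\]
which is \eqref{id2}. Finally, $fb/w=-\kappa^2F/r$, and \eqref{id3} follows from \eqref{Yalg}.
\end{proof}

We can now compare the two forms. The constant $C_0$ in the following definition is absolute and will be fixed in the proof of Theorem~\ref{comparison}.

\begin{definition}
On $D(\fa)=D(\fb)\times C_c^\infty(\Omega,\R^2)$ we define the primary form
\[
\fa(u,y)=\|\nabla y\|_\Omega^2+C_0\|\nabla u-y\|_\Omega^2.
\]
To a pair $(u,y)\in D(\fa)$ we associate the function $V=\Psi(|u|,|y|)\in D(\fb)$.
\end{definition}

Under the coupling condition $y=\nabla u$, the primary form is the plate energy $\|\Delta u\|_\Omega^2$. We write $\gamma=W'(0)/U(0)>0$, and $I$ is the identity matrix.

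\begin{theorem}\label{comparison}
For every $(u,y)\in D(\fa)$ there is a function $0\le\Ee\in L^2(\Omega)$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $\fa(u,y)-\beta^2\|y\|_\Omega^2=\fb(V)-\alpha^2\|V\|_\Omega^2+\|\Ee\|_\Omega^2$.
\item Almost everywhere on $\Omega\cap\{|y|<|u|\}$ we have
\begin{equation}\label{core}
|\nabla u|+|\nabla y+\gamma uI|\le C(|y|+\Ee).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Put $w=|y|$ and $\zeta=\nabla u-y$. With $f/w$ and $p$ evaluated at $(|u|,w)$, consider
\[
X=\operatorname{sgn}(u)\frac fw\,y+p\,\big(y\Div y-(y\cdot\nabla)y\big).
\]
By Lemma~\ref{identities}~(i), $\operatorname{sgn}(u)f/w$ and $py$ are Lipschitz functions of $(u,y)$. So $X$ is a Lipschitz field. It vanishes wherever $u=0$ or $y=0$, and in particular $\int_\Omega\Div X=0$. Let
\[
\Rr=|\nabla y|^2-\beta^2w^2-|\nabla V|^2+\alpha^2V^2-\Div X.
\]
We show that, for $C_0$ large enough, $\Ee^2:=\Rr+C_0|\zeta|^2$ is non-negative and satisfies (ii). Then (i) follows by integration.

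Almost everywhere on $\{u=0\}$ we have $\Div X=0$, $\nabla V=\nabla w$ and $\zeta=-y$, so that $\Rr\ge-\beta^2|\zeta|^2$. Almost everywhere on $\{y=0\}$ we have $\Div X=0$ and $\nabla y=0$, so that $\Rr=\Psi(1,0)^2(\alpha^2u^2-|\zeta|^2)$. Both claims thus hold on these two sets. As $\Rr$ is invariant under $(u,y)\mapsto(-u,-y)$, it remains to consider points with $u>0$ and $w>0$.

At such a point we use the frame $e_1=y/w$, $e_2=e_1^\perp$, and write $a_{ij}=e_i\cdot\partial_{e_j}y$. Then $\nabla w=(a_{11},a_{12})$, $\nabla u=(w+\zeta_1,\zeta_2)$ and $\Div(y/w)=a_{22}/w$. The field $y\Div y-(y\cdot\nabla)y$ has components $w(a_{22},-a_{21})$ and divergence $2\det\nabla y$. Therefore
\begin{align*}
\Div X={}&f_u(w+\zeta_1)+f_wa_{11}+\frac fwa_{22}+2k(a_{11}a_{22}-a_{12}a_{21})\\
&+wp_u\big(a_{22}(w+\zeta_1)-a_{21}\zeta_2\big),\\
\nabla V={}&\big(q+\ell(a_{11}-a)+\Psi_u\zeta_1,\ \ell a_{12}+\Psi_u\zeta_2\big).
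\end{align*}
So $\Rr$ is a polynomial of degree two in $a_{11}-a$, $a_{22}-b$, $a_{12}$, $a_{21}$, $\zeta_1$, $\zeta_2$. Its linear part vanishes by \eqref{id1} and \eqref{id2}. From \eqref{id1} we also get
\[
wf_u+af_w+2kab+w^2p_ub=2a^2-2q^2,
\]
so its constant term vanishes by \eqref{id3}. What remains is
\[
\Rr=\Qq(a_{11}-a,\,a_{22}-b,\,\zeta_1)+\Qq(a_{12},\,-a_{21},\,\zeta_2),
\]
where
\[
\Qq(\xi)=\xi_1^2+\xi_2^2-2k\xi_1\xi_2-(\ell\xi_1+\Psi_u\xi_3)^2-wp_u\xi_2\xi_3.
\]
Lemma~\ref{profiles} gives
\[
(1-\ell^2)\xi_1^2-2k\xi_1\xi_2+\xi_2^2\ge\tfrac25s^2\xi_1^2-s|\xi_1\xi_2|+\xi_2^2\ge\tfrac1{15}s^2\xi_1^2+\tfrac14\xi_2^2.
\]
Since $|\Psi_u|\le Cs$ and $|wp_u|\le C$, Young's inequality yields
\[
\Qq(\xi)\ge\tfrac1{20}(s^2\xi_1^2+\xi_2^2)-C\xi_3^2.
\]
For large $C_0$ we obtain
\[
\Ee^2\ge\tfrac1{20}s^2\,\big|\nabla y-a\,e_1\otimes e_1-b\,e_2\otimes e_2\big|^2+|\zeta|^2.
\]
If $w<u$, then $s\ge c$. Moreover, $a/u$ and $b/u$ are smooth functions of $w/u\in[0,1]$ which take the value $-\gamma$ at $0$. Hence $|a+\gamma u|+|b+\gamma u|\le Cw$, and \eqref{core} follows.
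\end{proof}

\begin{remark}
If $v\in C_c^\infty(\Omega,\R^2)$ is divergence-free, then $v^\perp=\nabla u$ for some $u\in D(\fb)$. Theorem~\ref{comparison} and Lemma~\ref{scalar}~(i) then give $\|\nabla v\|_\Omega\ge\beta\|v\|_\Omega$ at once, however many holes $\Omega$ has.
\end{remark}

\section{Application to the Lam\'e and Stokes systems}\label{application}
For a general field $v$, we will take for $u$ the stream function of its divergence-free part. The error $\|\nabla u-v^\perp\|_\Omega$ then has the form $\int_\Omega v\cdot\nabla\psi$ with $\|\nabla\psi\|_\Omega=1$. We prove two bounds for such integrals. The first holds for all fields, while the second is sharper and concerns almost extremal ones.

\subsection{On the gradient part of an arbitrary field}
\begin{lemma}\label{interpolation}
Let $v\in C_c^\infty(\Omega,\R^2)$ and $\psi\in C^\infty(\overline\Omega)$ with $\|\nabla\psi\|_\Omega=1$. Then
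\[
\Big|\int_\Omega v\cdot\nabla\psi\Big|\le C\|\Div v\|_{L^1}^{1/3}\|\nabla v\|_{L^1}^{2/3}.
\]
\end{lemma}

\begin{proof}
For $j\in\mathbb Z$ put $\Omega_j=\{j<\psi<j+1\}$, $N_j=\|v\|_{\Omega_j}$ and $d_j=\|\nabla\psi\|_{\Omega_j}$, so that $\sum_jd_j^2=1$. The number
\[
I_j=\int_{\Omega_j}v\cdot\nabla\psi=-\int_\Omega\min\{(\psi-j)_+,1\}\Div v
\]
satisfies both $|I_j|\le\|\Div v\|_{L^1}$ and $|I_j|\le N_jd_j$.

Let $\chi_j=(1-\dist(\psi,[j,j+1]))_+$. At each point at most three of these functions are non-zero. We apply the planar Sobolev inequality $\|g\|_{L^2}\le C\|\nabla g\|_{L^1}$ to each $\chi_j|v|$, and then to $|v|$. This gives
\[
\sum_jN_j\le C\int_\Omega\big(|\nabla v|+|v||\nabla\psi|\big)\le C\big(\|\nabla v\|_{L^1}+\|v\|_\Omega\big)\le C\|\nabla v\|_{L^1}.
\]
By H\"older's inequality,
\[
\sum_j|I_j|\le\|\Div v\|_{L^1}^{1/3}\sum_j(N_jd_j)^{2/3}\le\|\Div v\|_{L^1}^{1/3}\Big(\sum_jN_j\Big)^{2/3}.\qedhere
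\]
\end{proof}

\subsection{On almost extremal pairs}
In this subsection we work under the following assumption, with $\eps_0$ taken from Lemma~\ref{scalar}.

\begin{hyp}\label{hypeps}
The pair $(u,y)\in D(\fa)$ satisfies $\|V\|_\Omega=1$ and
\[
\fb(V)-\alpha^2+\|\Ee\|_\Omega^2\le\eps\qquad\text{for some }\eps\in(0,\eps_0].
\]
\end{hyp}

The next lemma is our substitute for a relative isoperimetric inequality in $\Omega$. The smallness of $\delta$ alone does not imply it, since $\fb$ does not notice a thin hole along a level line of $V$. Such holes are detected by \eqref{core}, because $y$ vanishes on them.

\begin{lemma}\label{relative}
Assume Hypothesis~\ref{hypeps}. Let $\sigma$ be a regular value of $\psi\in C^\infty(\overline\Omega)$, and put $T=\Omega\cap\{\psi>\sigma\}$ and $\Sigma=\Omega\cap\{\psi=\sigma\}$. Suppose that $|T|\le\pi/2$, and write $J=\int_\Sigma|y|\dx\mathcal H^1$.
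\begin{enumerate}[\upshape(i)]
\item There is an absolute constant $\rho_0\in(0,1)$ such that, for $0<\rho\le\rho_0$,
\[
\int_{T\cap\{|y|<\rho|u|\}}|u|\le C\Big(\rho^{3/2}\int_T|y|+J+\int_T\Ee\Big).
\]
\item We have $\|y\|_T\le C(J+\eps^{5/8})$ and $|T|^2\le C(J+\eps^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\omega(t)=\max\{t,\rho\}^{-3/2}$ and $\vartheta=(\omega-1)_+$. With $t=|y|/|u|$, consider the field $X=\operatorname{sgn}(u)\vartheta(t)y$. It is Lipschitz with compact support in $\Omega$, vanishes where $|y|\ge|u|$, and satisfies $|X|\le\rho^{-3/2}|y|$. On $\{t<1\}$, estimate \eqref{core} gives almost everywhere
\[
-\Div X\ge\gamma|u|\big(2\vartheta+t\vartheta'(t)\big)-C\big(\vartheta+t|\vartheta'(t)|\big)(|y|+\Ee).
\]
There we have $2\vartheta+t\vartheta'\ge\omega/2-2$ and $\vartheta+t|\vartheta'|\le5\omega/2$. Hence
\[
-\Div X\ge|u|\Big[\omega(t)\Big(\frac\gamma2-Ct\Big)-2\gamma\Big]-C\rho^{-3/2}\Ee.
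\]
Choose $\rho_0$ so small that the square bracket is at least $\gamma\omega(t)/4$ whenever $t,\rho\le\rho_0$. For $\rho_0<t<1$ the bracket is bounded and $|u|\le|y|/\rho_0$. Thus, almost everywhere in $\Omega$,
\[
\frac\gamma4\rho^{-3/2}|u|\mathbf 1_{\{|y|<\rho|u|\}}\le-\Div X+C|y|+C\rho^{-3/2}\Ee.
\]
Integration over $T$ proves (i).

(ii) For $\rho\le\rho_0$ to be fixed below, put
\[
V_0=\min\{V,t_0\},\qquad\widetilde V=\min\{V_0,K_0|y|/\rho\},\qquad Z=V_0-\widetilde V.
\]
The function $\widetilde V$ has compact support in $\Omega$. By \eqref{equiv}, $Z>0$ implies $|y|<\rho|u|$. On the part of $\Omega$ where this holds, \eqref{core} shows that $Z+|\nabla Z|\le C\rho^{-1}(|u|+\Ee)$. So (i) gives
\begin{equation}\label{Zbound}
\int_T(Z+|\nabla Z|)\le C\rho^{1/2}\|y\|_T+C\rho^{-1}\big(J+\eps^{1/2}|T|^{1/2}\big).
\end{equation}

We cut $V_0$ into the two non-negative functions $V_1=\widetilde V\mathbf 1_T$ and $V_2=V_0-V_1$. Their total variations on $\R^2$ satisfy
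\begin{equation}\label{cut}
\operatorname{TV}(V_1)+\operatorname{TV}(V_2)\le\int_{\R^2}|\nabla V_0|+2\int_T|\nabla Z|+2K_0\rho^{-1}J.
\end{equation}
For $0<t<t_0$ let $m_T(t)=|T\cap E_t|$ and $\widetilde m(t)=|T\cap\{\widetilde V>t\}|\le m_T(t)$. By the coarea formula and the isoperimetric inequality, the left-hand side of \eqref{cut} is at least
\[
\sqrt{4\pi}\int_0^{t_0}\Big(\sqrt{\widetilde m}+\sqrt{m-m_T}\Big)\dx t.
\]
By \eqref{deficit}, we have $\int_{\R^2}|\nabla V_0|\le\sqrt{4\pi}\int_0^{t_0}\sqrt m\dx t+C\eps$. Since $\widetilde m\le\pi/2$ and $m\ge3\pi/4$,
\[
\sqrt m-\sqrt{m-m_T}\le\frac{m_T}{\sqrt m}\le\sqrt{\tfrac23\widetilde m}+(m_T-\widetilde m).
\]
Moreover, $\int_0^{t_0}(m_T-\widetilde m)\dx t=\int_TZ$. Inserting all this in \eqref{cut} and using Minkowski's inequality, we arrive at
\begin{equation}\label{Vtilde}
\|\widetilde V\|_T\le\int_0^{t_0}\sqrt{\widetilde m}\dx t\le C\Big(\eps+\int_T(Z+|\nabla Z|)+\rho^{-1}J\Big).
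\end{equation}

By \eqref{equiv}, we have $|y|\le C\widetilde V+C(V-t_1)_+$ with $C$ independent of $\rho$. We combine this with \eqref{top}, \eqref{Zbound} and \eqref{Vtilde}, and fix $\rho$ so small that the term $C\rho^{1/2}\|y\|_T$ can be absorbed. The result is
\begin{equation}\label{almost}
\|y\|_T\le C\big(J+\eps+\eps^{1/2}|T|^{1/2}\big).
\end{equation}
Together with (i) and \eqref{equiv}, this gives $\int_TV\le C(J+\eps^{1/2})$, and \eqref{nondeg} yields the bound for $|T|$. Finally, that bound implies
\[
\eps^{1/2}|T|^{1/2}\le C\big(\eps^{1/2}J^{1/4}+\eps^{5/8}\big)\le C\big(J+\eps^{5/8}\big),
\]
which we insert in \eqref{almost}.
\end{proof}

The decisive point in the next estimate is that the exponent of $\eps$ exceeds $\frac12$.

\begin{proposition}\label{gradientpart}
Assume Hypothesis~\ref{hypeps} with $y=v^\perp$. For every $\psi\in C^\infty(\overline\Omega)$ with $\|\nabla\psi\|_\Omega=1$ we have
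\[
\Big|\int_\Omega v\cdot\nabla\psi\Big|\le C\big(\|\Div v\|_\Omega+\eps^{5/8}\big).
\]
\end{proposition}

\begin{proof}
After subtracting a constant, both $\{\psi>0\}$ and $\{\psi<0\}$ have area at most $\pi/2$. By symmetry it suffices to treat $\psi_+$. For $\sigma\ge0$ let
\[
T_\sigma=\Omega\cap\{\psi>\sigma\},\qquad N(\sigma)=\|v\|_{T_\sigma},\qquad J(\sigma)=\int_{\{\psi=\sigma\}}|v|\dx\mathcal H^1.
\]
The coarea formula gives
\[
\int_\sigma^\infty J=\int_{T_\sigma}|v||\nabla\psi|\le N(\sigma).
\]
Almost every level is regular, and $N(\sigma)$ and $|T_\sigma|$ are non-increasing. Averaging Lemma~\ref{relative}~(ii) over the levels in $(\sigma,\sigma+h)$, we therefore obtain
\[
N(\sigma+h)\le\frac ChN(\sigma)+C\eps^{5/8},\qquad|T_{\sigma+h}|^2\le\frac ChN(\sigma)+C\eps^{1/2}.
\]
We take $h=2C$ and iterate, starting from $N(0)\le K_0$. With an absolute constant $c_1>0$ this gives
\[
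N(\sigma)\le C\big(e^{-c_1\sigma}+\eps^{5/8}\big),\qquad|T_\sigma|^{1/2}\le C\big(e^{-c_1\sigma/4}+\eps^{1/8}\big).
\]
Let $\sigma_*=c_1^{-1}\log(1/\eps)$ and $\psi_*=\min\{\psi_+,\sigma_*\}$. Then $N(\sigma_*)\le C\eps^{5/8}$ and
\[
\|\psi_*\|_\Omega\le\int_0^{\sigma_*}|T_\sigma|^{1/2}\dx\sigma\le C\big(1+\eps^{1/8}\log(1/\eps)\big)\le C.
\]
The claim now follows from
\[
\int_\Omega v\cdot\nabla\psi_+=-\int_\Omega\psi_*\Div v+\int_{T_{\sigma_*}}v\cdot\nabla\psi.\qedhere
\]
\end{proof}

To control the shape of $\Omega$, we use the theorem of Brasco, De Philippis and Velichkov \cite{BDV15}. It states that the first eigenvalue $\lambda_1$ of the Dirichlet Laplacian on an open planar set $O$ of finite area satisfies
\begin{equation}\label{BDV}
|O|\lambda_1(O)\ge\pi\alpha^2+c\,\Aa(O)^2.
\end{equation}

\begin{proposition}\label{asymmetry}
Under Hypothesis~\ref{hypeps} we have $\Aa(\Omega)^2\le C\eps$.
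\end{proposition}

\begin{proof}
We fill the holes on which $V$ is large and push $V$ down to zero on the others. For $t_2\in(0,t_0/2)$ put
\[
O=\Omega\cup E_{t_2},\qquad\widehat V=\min\{V,\,K_0|y|+2(V-t_2)_+\}.
\]
Then $\widehat V\in D(\fb)$ vanishes outside $O$, so $\widehat V\in H^1_0(O)$. On $A=\Omega\cap\{\widehat V\ne V\}$ we have $V<2t_2$ and $|y|<|u|$. Hence \eqref{equiv} and \eqref{core} give
\[
|\nabla V|+|\nabla\widehat V|\le C(t_2+\Ee)\quad\text{almost everywhere on }A.
\]
Fix $t_2$ such that $Ct_2\le c_0/2$. Then $c_0/2\le(c_0-|\nabla V|)_++C\Ee$ on $A$, and \eqref{deficit} shows that $|A|\le C\eps$. Consequently,
\[
\|\nabla\widehat V\|_O^2\le\alpha^2+C\eps,\qquad\|\widehat V\|_O^2\ge1-C\eps.
\]
For $t<t_2$, the set $E_t$ contains $O\setminus\Omega$, so that $\delta(t)\ge\sqrt{4\pi}(\sqrt{|O|}-\sqrt\pi)$. By \eqref{deficit}, $|O\setminus\Omega|\le C\eps$. Since $\Aa\le2$, we may assume that $\eps$ is small. Then $|O|\lambda_1(O)\le\pi\alpha^2+C\eps$, and \eqref{BDV} gives $\Aa(\Omega)\le\Aa(O)+C\eps\le C\eps^{1/2}$.
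\end{proof}

\subsection{On the first eigenvalue}
We now drop Hypothesis~\ref{hypOmega} and prove the main result.

\begin{theorem}\label{FK}
There are absolute constants $\tau_0<\infty$ and $c>0$ such that every non-empty open set $\Omega\subset\R^2$ of finite area satisfies
\[
|\Omega|\,\Lambda_\tau(\Omega)\ge\pi j_{1,1}^2+c\,\Aa(\Omega)^2\qquad\text{for all }\tau\in[\tau_0,\infty].
\]
For these $\tau$, disks satisfy $|\Omega|\Lambda_\tau(\Omega)=\pi j_{1,1}^2$, and every set with this property coincides with a disk up to a null set.
\end{theorem}

\begin{proof}
The rotational field shows that $\Lambda_\tau(\DD)\le\beta^2$, so the last sentence follows from the inequality. Since $\Lambda_\tau$ is non-decreasing in $\tau$, it suffices to prove
\begin{equation}\label{goal}
|\Omega|\big(\|\nabla v\|_\Omega^2+\tau_0\|\Div v\|_\Omega^2\big)\ge\big(\pi\beta^2+c\,\Aa(\Omega)^2\big)\|v\|_\Omega^2
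\end{equation}
for $0\ne v\in C_c^\infty(\Omega,\R^2)$. We exhaust $\Omega$ by smooth bounded open sets containing the support of $v$. Their areas and asymmetries converge to those of $\Omega$. After scaling, we may thus assume Hypothesis~\ref{hypOmega}.

On each component of $\Omega$, solve $\Delta\phi=\Div v$ with homogeneous Neumann condition. Then $\phi\in C^\infty(\overline\Omega)$, and $v-\nabla\phi$ is divergence-free and tangent to $\partial\Omega$. Its extension by zero is therefore divergence-free on $\R^2$, so there is $u\in D(\fb)$ with $\nabla u=(v-\nabla\phi)^\perp$ in $\Omega$. With $y=v^\perp$ we have $(u,y)\in D(\fa)$ and
\begin{equation}\label{helmholtz}
\|\nabla u-y\|_\Omega^2=\|\nabla\phi\|_\Omega^2=\int_\Omega v\cdot\nabla\phi.
\end{equation}
We normalize $v$ so that $\|V\|_\Omega=1$, whence $\|v\|_\Omega\le K_0$. Put $\eps=\fb(V)-\alpha^2+\|\Ee\|_\Omega^2\ge0$. Theorem~\ref{comparison} states that
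\begin{equation}\label{balance}
\|\nabla v\|_\Omega^2-\beta^2\|v\|_\Omega^2=\eps-C_0\|\nabla\phi\|_\Omega^2.
\end{equation}
We claim that, for an absolute constant $\tau_0$,
\begin{equation}\label{absorb}
C_0\|\nabla\phi\|_\Omega^2\le\frac\eps2+\tau_0\|\Div v\|_\Omega^2.
\end{equation}
We may assume $\nabla\phi\ne0$ and put $\psi=\phi/\|\nabla\phi\|_\Omega$.

If $\eps\le\eps_0$, then \eqref{helmholtz} and Proposition~\ref{gradientpart} give
\[
C_0\|\nabla\phi\|_\Omega^2\le C\|\Div v\|_\Omega^2+C\eps^{5/4}.
\]
This includes the case $\eps=0$, in which Hypothesis~\ref{hypeps} holds with every small positive number. Hence \eqref{absorb} holds whenever $\eps\le\eps_1$, for a suitable absolute constant $\eps_1>0$.

If $\eps>\eps_1$, then \eqref{balance} gives $\|\nabla v\|_\Omega^2\le\beta^2K_0^2+\eps\le C\eps$. By \eqref{helmholtz} and Lemma~\ref{interpolation},
\[
C_0\|\nabla\phi\|_\Omega^2\le C\|\Div v\|_\Omega^{2/3}\eps^{2/3},
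\]
and \eqref{absorb} follows from Young's inequality.

Combining \eqref{balance} and \eqref{absorb}, we obtain
\[
\|\nabla v\|_\Omega^2+\tau_0\|\Div v\|_\Omega^2-\beta^2\|v\|_\Omega^2\ge\frac\eps2.
\]
Finally, $\Aa(\Omega)^2\le C\eps$. This is Proposition~\ref{asymmetry} if $\eps\le\eps_0$, and it is trivial otherwise. As $\|v\|_\Omega\le K_0$, we have proved \eqref{goal}.
\end{proof}

\begin{remark}~
\begin{enumerate}[(i)]
\item The theorem extends to the quasi-open sets considered in \cite{HMP24,HLP24}, because such a set is contained in open sets whose area exceeds its own by arbitrarily little.
\item The exponent $2$ is optimal. Let $v$ be the rotational field on $\DD$ and $A_t=\operatorname{diag}(e^t,e^{-t})$. The field $A_tv\circ A_t^{-1}$ is divergence-free on the ellipse $A_t\DD$, and its Rayleigh quotient is a smooth even function of $t$. So $\Lambda_\tau(A_t\DD)\le\beta^2+Ct^2$ for small $t$, whereas $\Aa(A_t\DD)\ge c|t|$.
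\end{enumerate}
\end{remark}

\section{Further consequences}\label{further}
We close with one consequence for elastic bodies and one for viscous flows.

\subsection{The critical Poisson ratio}
Recall that $\tau=1/(1-2\nu)$. We use two results of \cite{HLP24}: the disk does not minimize $\Lambda_\tau$ at given area if $0\le\nu\le0.4$, and $\Lambda_\tau(\DD)=j_{1,1}^2$ if $\nu\ge0.35$.

\begin{corollary}
There is $\widehat\nu\in(0.4,0.5)$ with the following property. For $\nu\in[0,\frac12)$, the disk minimizes the first eigenvalue of \eqref{lame1}--\eqref{lame2} among open sets of the same area if and only if $\nu\ge\widehat\nu$.
\end{corollary}

\begin{proof}
Consider the set of all $\nu\in[0,\frac12)$ for which $|\Omega|\Lambda_\tau(\Omega)\ge\pi\beta^2$ holds for every $\Omega$. The Rayleigh quotient of a fixed field is continuous and non-decreasing in $\nu$. By Theorem~\ref{FK}, this set is therefore a non-empty interval $[\widehat\nu,\frac12)$. On it the disk is a minimizer, since $\Lambda_\tau(\DD)\le\beta^2$. In particular $\widehat\nu>0.4$. For $0.4<\nu<\widehat\nu$, some set of area $\pi$ satisfies $\Lambda_\tau(\Omega)<\beta^2=\Lambda_\tau(\DD)$.
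\end{proof}

\subsection{Asymptotic behavior of viscous flows}
\begin{corollary}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Every Leray solution of the Navier--Stokes equations in $\Omega$ with unit viscosity, no external force and no-slip boundary condition satisfies
\[
\|v(t)\|_\Omega\le\exp\Big(-\frac{\pi j_{1,1}^2}{|\Omega|}\,t\Big)\|v(0)\|_\Omega\qquad(t\ge0).
\]
The constant $\pi j_{1,1}^2$ cannot be increased.
\end{corollary}

\begin{proof}
In two dimensions, Leray solutions satisfy the energy identity $\frac{\mathrm d}{\mathrm dt}\|v\|_\Omega^2=-2\|\nabla v\|_\Omega^2$, see \cite[Chapter~III]{Tem77}. The estimate follows from Theorem~\ref{FK} with $\tau=\infty$. On $\DD$, the field $e^{-\beta^2t}J_1(\beta r)e_\theta$ is a solution, because its convective term is a gradient, and it gives equality.
\end{proof}

\end{document}
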